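\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
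\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ERM}{\mathrm{ERM}}
\newcommand{\SCO}{\mathrm{SCO}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Private Convex Optimization in Every Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study private minimization of non-smooth convex losses over an arbitrary convex body $\cK\subset\R^d$, when the losses are Lipschitz in an arbitrary norm. We show that one geometric quantity governs the problem: the least Gaussian width $\Gamma$ of $\cK$ over all coordinate systems in which gradients have Euclidean length at most one. Under $\mu$-Gaussian differential privacy (GDP) with $n$ users, excess empirical risk $3\Gamma/(n\mu)$ is always achievable. For $n\ge 8d/\mu$ this is optimal \emph{for each body and each norm}, up to a factor $O(\log^{5/2}d)$ in general, $O(\log d)$ for centrally symmetric bodies, and a constant for $K$-convex ones. In the corresponding range under $(\eps,\delta)$-DP, the optimal population loss is $\widetilde\Theta(\Rad_n+\Gamma/(n\eps))$, where $\Rad_n$ is the Rademacher complexity of linear losses.

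We also prove the following.
\begin{itemize}
\item \emph{Every} private algorithm has excess population loss at most a constant times its excess empirical risk plus $O(\Rad_n)$.
\item For all sample sizes, we find the rate up to logarithms whenever the domain and norm are invariant under signed permutations. Under GDP we find the empirical rates for $\ell_p$ with $p>2$ and for $\ell_1$ up to constants, addressing two questions of Gopi, Lee, Liu, Shen and Tian.
\item The regularized exponential mechanism is not universally optimal. On some domains it loses a factor $\sqrt{d/\log d}$, whichever regularizer is used.
\end{itemize}
\end{abstract}

\newpage
{\hypersetup{linkcolor=black}\tableofcontents}
\newpage

\section{Introduction}

Differential privacy (DP) \cite{DMNS06,DKM06} limits how much the output of a computation can depend on one person's data. Call two datasets \emph{neighbors} if they differ in one entry.

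\begin{definition}[DP and Gaussian DP]
A mechanism $\cM$ is $(\eps,\delta)$-DP if $\Pr[\cM(\cD)\in E]\le e^\eps\Pr[\cM(\cD')\in E]+\delta$ for all neighbors $\cD,\cD'$ and all events $E$. It is $\mu$-GDP \cite{DRS22} if, for all neighbors, some randomized map sends $\cN(0,1)$ to $\cM(\cD)$ and $\cN(\mu,1)$ to $\cM(\cD')$.
\end{definition}

Throughout, $\eps,\mu\in(0,\frac1{10}]$ and $0<\delta\le\eps/(10n)$, where $n$ is the number of users.

A \emph{geometry} consists of a convex body $\cK\subset\R^d$ and a norm $\|\cdot\|$. The two need not be related. We write $\cG$ for the unit ball of the dual norm. A \emph{loss} is a convex function on $\R^d$ that is $1$-Lipschitz in $\|\cdot\|$, so its subgradients lie in $\cG$.\footnote{Any convex function that is $1$-Lipschitz on $\cK$ extends to such a function. Other Lipschitz constants are handled by scaling.} Each user holds one loss.

\paragraph{DP Empirical Risk Minimization (DP-ERM)}
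Given $\cD=(f_1,\dots,f_n)$, let $F_\cD=\frac1n\sum_if_i$. The task is to output a point of $\cK$ with small \emph{excess empirical risk}
\[
\E F_\cD(\cM(\cD))-\min_{x\in\cK}F_\cD(x).
\]
Let $\ERM(\mu)$ and $\ERM(\eps,\delta)$ be the minimax values of this risk under the two privacy notions.

On the Euclidean unit ball the rate is $\sqrt{d\log(1/\delta)}/(n\eps)$ \cite{BST14}. Other geometries have been studied one family at a time, mostly $\ell_p$ spaces \cite{AFKT21,BGN21,LLL21,VHA25}. Two general upper bounds are known. Gopi, Lee, Liu, Shen and Tian \cite{GLLST23} obtain $O(\sqrt{d\Theta}/(n\mu))$, where $\Theta$ is the range on $\cK$ of a function that is $1$-strongly convex in $\|\cdot\|$. For the Euclidean norm, Talwar, Thakurta and Zhang \cite{TTZ14} replace $\sqrt d$ by a Gaussian width (see also \cite{SZW23}). For non-smooth losses their bound also pays for the range of a strongly convex potential. Neither result comes with a lower bound for a general geometry. Even the rates for $\ell_1$ and for $\ell_p$ with $p>2$ are left open in \cite{GLLST23}.

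By contrast, linear queries have a geometric theory that gives nearly optimal error for each individual workload \cite{HT10,NTZ13,NT24}. It is natural to ask for the same in optimization.

\begin{question}\label{q:erm}
Which property of a geometry determines the price of privacy, and which algorithm achieves that price in all geometries?
\end{question}

\paragraph{DP Stochastic Convex Optimization (DP-SCO)}
Here the losses are drawn independently from a distribution $\cP$ with mean $F_\cP=\E_{f\sim\cP}f$. The \emph{excess population loss} is $\E F_\cP(\cM(\cD))-\min_\cK F_\cP$, and $\SCO(\eps,\delta)$ denotes its minimax value. Generic conversions from DP-ERM gave suboptimal rates \cite{BST14}. The optimal Euclidean rate was later reached by arguments tailored to particular algorithms: uniform stability \cite{BFTT19}, localization \cite{FKT20} and Wasserstein stability \cite{GLL22}.

\begin{question}\label{q:sco}
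Does optimal private generalization require anything beyond privacy and small empirical risk?
\end{question}

\paragraph{Exponential Mechanism}
The starting point of this work is the theorem of Gopi, Lee and Liu \cite{GLL22} that the exponential mechanism \cite{MT07}, with an $\ell_2^2$ regularizer, matches noisy gradient descent on the Euclidean ball. Other regularizers make it optimal in $\ell_p$ for $1<p<2$ \cite{GLLST23}.

\begin{question}\label{q:exp}
Does every geometry have a regularizer for which the exponential mechanism is nearly optimal?
\end{question}

\subsection{Our Contributions}

Let $h(y)=\max_{x\in\cK}\ip yx$, let $Z\sim\cN(0,I_d)$, and let $B_p$ be the unit $\ell_p$ ball. Define
\begin{equation}\label{eq:gamma}
\Gamma=\min\big\{\E h(SZ):\ S\in\R^{d\times d},\ \cG\subseteq SB_2\big\}.
\end{equation}
Let $\kappa$ be the $K$-convexity constant of $\cK-\cK$ (Definition~\ref{def:K}). It is at most $O(\log 2d)$ for every body. It equals $1$ for ellipsoids, and is $O_p(1)$ for $\ell_p$ and Schatten-$p$ balls with $1<p<\infty$. Put
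\[
L_\cK=\begin{cases}\kappa&\text{if $\cK$ is centrally symmetric,}\\ \kappa\log^{3/2}(2d)&\text{otherwise.}\end{cases}
\]
The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide absolute constants. Our main theorem answers Question~\ref{q:erm}.

\begin{theorem}[DP-ERM]\label{thm:main-erm}
In every geometry,
\[
\frac{\Gamma}{L_\cK\,n\mu}\lesssim\ERM(\mu)\le\frac{3\Gamma}{n\mu},
\qquad
\frac{\Gamma}{L_\cK\,n\eps}\lesssim\ERM(\eps,\delta)\le\frac{6\Gamma\sqrt{\log(1/\delta)}}{n\eps}.
\]
The upper bounds hold for all $n$. The lower bounds hold for $n\ge8d/\mu$ and $n\ge8d/\eps$, respectively.
\end{theorem}

The gap $L_\cK$ does not depend on the norm of the losses. For example, on a Euclidean ball the theorem gives the GDP rate up to an absolute constant for \emph{every} Lipschitz norm. Given the matrix $S$, which does not depend on the data, the algorithm needs polynomially many subgradients and linear optimizations over $\cK$. We always have $\Gamma\le\sqrt{2d\Theta}$ (Remark~\ref{rem:theta}), so the bound of \cite{GLLST23} follows as well.

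For the population loss, let $\xi_i$ be independent uniform signs and set
\[
\Rad_n=\frac1n\max_{g_1,\dots,g_n\in\cG}\E h\Big(\sum_{i=1}^n\xi_ig_i\Big).
\]
The answer to Question~\ref{q:sco} is that nothing more is required.

\begin{theorem}[DP-SCO]\label{thm:main-sco}
In every geometry, any $(\eps,\delta)$-DP algorithm with excess empirical risk at most $\alpha$ has excess population loss at most $2\alpha+3\Rad_n$. Moreover,
\[
\Rad_n+\frac{\Gamma}{L_\cK\,n\eps}\lesssim\SCO(\eps,\delta)\lesssim\Rad_n+\frac{\Gamma\sqrt{\log(1/\delta)}}{n\eps},
\]
where the lower bound assumes $n\ge8d/\eps$. If $n\ge d\log(1/\delta)/\eps^2$, then $\SCO(\eps,\delta)$ is within an absolute constant of the non-private minimax loss.
\end{theorem}

Some condition like $n\gtrsim d/\mu$ is necessary in Theorem~\ref{thm:main-erm}, because the rate can change form in higher dimension. We determine it there for several broad families.

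\begin{theorem}[All sample sizes, Informal]\label{thm:main-high}
Let $N=n\mu$. For the unit $\ell_p$ ball with $\ell_p$-Lipschitz losses, and all $n$ and $d$,
\[
\ERM(\mu)=\Theta_p\Big(\min\Big\{1,\Big(\frac{\sqrt d}{N}\Big)^{2/p},\frac{d^{1-1/p}}{N}\Big\}\Big)\quad\text{for }2<p\le\infty,
\]
and $\ERM(\mu)\asymp\min\{1,\sqrt d/N\}$ for $p=1$. Explicit formulas give $\ERM(\mu)$ up to logarithmic factors, again for all $n$ and $d$, in each of the following cases:
\begin{itemize}
\item $\cK$ and $\cG$ are invariant under permutations and sign changes of coordinates;
\item the norm is Euclidean and $\cK$ is arbitrary.
\end{itemize}
\end{theorem}

The middle $\ell_p$ term was proved as a lower bound for DP-SCO by Voitovych et al.\ \cite{VHA25}. To our knowledge no matching algorithm was known. For $\ell_1$, it was suggested in \cite{GLLST23} that an extra factor $\sqrt{\log d}$ might be necessary; it is not. Table~\ref{tab} compares the upper bounds.

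\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
Geometry&Previous&This paper\\\hline\hline
Arbitrary&$\sqrt{d\Theta}/N$ \cite{GLLST23}&$\Gamma/N$\\\hline
$\ell_2$ norm, polytope in $B_2$ with $k$ vertices&$(\log k)/N$ \cite{TTZ14}&$\sqrt{\log k}/N$\\\hline
$\ell_p$, $2<p<\infty$, $\sqrt d\le N\le d$&$d^{1-1/p}/N$ \cite{BGN21,GLLST23}&$(\sqrt d/N)^{2/p}$\\\hline
$\ell_1$&$\sqrt{d\log d}/N$ \cite{GLLST23}&$\sqrt d/N$\\\hline
\end{tabular}
\caption{Excess empirical risk for non-smooth losses, with constants omitted. Here $N=n\mu$ under GDP and $N=n\eps/\sqrt{\log(1/\delta)}$ under $(\eps,\delta)$-DP. The bound in \cite{TTZ14} has further logarithms in $n/\delta$.}
\label{tab}
\end{table}

Finally, the answer to Question~\ref{q:exp} is negative.

\begin{theorem}[Exponential mechanism, Informal]\label{thm:main-exp}
Let the norm be Euclidean, let $\cK$ have diameter $D$, and let $n$ be large. For every regularizer and temperature, a $\mu$-GDP exponential mechanism has excess empirical risk $\Omega(D\sqrt d/(n\mu))$. For $\cK=B_1$ this holds once $n\ge2d/\mu$, whereas $\ERM(\mu)\lesssim\sqrt{\log d}/(n\mu)$.
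\end{theorem}

We do not characterize arbitrary geometries when $n\eps\ll d$. Under $(\eps,\delta)$-DP our bounds also leave a factor $\sqrt{\log(1/\delta)}$, and we have not optimized the running time.

\section{Techniques}

\subsection{A Potential That Absorbs the Noise}

The usual analysis of private mirror descent pays for the range of a regularizer, and then pays again for a second-order term created by the noise. We avoid the second payment. The algorithm keeps a noisy sum of gradients, and its potential is the support function $h$ averaged over \emph{all the privacy noise still to be added}. Adding the next noise vector leaves the expected potential unchanged. The entire cost of privacy is therefore the initial potential, which is a Gaussian width.

Smoothed support functions, random playout and heat-equation potentials come from online learning \cite{ALST14,RSS12,KKW20}. The point here is to make the smoothing coincide with the future privacy noise.

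\subsection{Generalization of Private Algorithms}

Privacy changes the expectation of a nonnegative function by a factor of at most $e^\eps$, apart from a $\delta$ term (see, e.g., \cite{DFH15}). Applied to the loss itself, this costs $\eps$ times its range, which is too much. We first subtract a mean-zero linear function from each loss, so that it is minimized at the population optimum. The factor $e^\eps$ then multiplies only the excess risk, and the linear corrections cost $O(\Rad_n)$. Carmon, Livni and Yehudayoff \cite{CLY24} used this decomposition, together with a covering argument, to study non-private ERM.

\subsection{Hard Instances from the Optimal Ellipsoid}

Choose coordinates in which $S=I$ solves \eqref{eq:gamma}. The optimality conditions provide a distribution on unit vectors $g\in\cG$, with second moment $A$, such that $\Gamma AZ$ is the linear part of the $\cK$-valued map $\nabla h(Z)$. By $K$-convexity, a symmetric $\cK$ then contains most of a Gaussian of the form $c(\Gamma/\kappa)AZ$. We build a convex objective whose minimizer has roughly this law. Solving it would estimate the forms $\ip g\theta$ of a data-dependent vector $\theta$ more accurately than privacy permits. For non-symmetric bodies we pass to volumes and use regression losses.

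The closest earlier argument is that of Dadush, Nikolov, Talwar and Tomczak-Jaegermann \cite{DNTT18}. They show that essentially the quantity \eqref{eq:gamma} characterizes vector balancing in symmetric bodies up to $O(\kappa\log^{3/2}d)$. The combination of duality and $K$-convexity, and the passage to a volume bound, follow their ideas. What we add is the conversion into hard private optimization problems. For symmetric bodies our conversion uses all scales of $A$ at once and avoids the factor $\log^{3/2}d$.

\subsection{Lifting in High Dimension}

When $d$ is large, a single ellipsoid is too crude. We write a point of $\cK$ as a sum of pieces, grouped by the size of their coordinates, and give each piece its own Euclidean scale. In this larger space every loss is uniformly close to a convex function with a small Euclidean Lipschitz constant. The same algorithm then applies. The matching lower bounds use fingerprinting \cite{BUV14,SU17} on disjoint blocks of coordinates.

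\section{Preliminaries}

A convex body is a compact convex set with nonempty interior. We write $D$ for the diameter of $\cK$ in $\|\cdot\|$. The Gaussian width of a compact set $\cL$ is $w(\cL)=\E\max_{x\in\cL}\ip Zx$. The function $h$ is differentiable almost everywhere, and there $\nabla h(y)$ is the maximizer of $\ip y\cdot$ on $\cK$. Each loss comes with a fixed measurable choice of subgradient $\nabla f$.

\subsection{Differential Privacy}

We use three facts from \cite{DRS22}. An adaptive composition of $T$ mechanisms, each $(\mu/\sqrt T)$-GDP, is $\mu$-GDP. A $\mu$-GDP mechanism is $b\mu$-GDP for datasets differing in $b$ entries. Lastly, $\mu$-GDP implies $(\eps,\delta')$-DP with $\delta'=\Pr[\cN(0,1)\ge\eps/\mu-\mu/2]$. In particular,
\begin{equation}\label{eq:convert}
\mu\text{-GDP with }\mu=\frac{\eps}{2\sqrt{\log(1/\delta)}}\quad\text{implies}\quad(\eps,\delta)\text{-DP}.
\end{equation}

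To treat both notions together in lower bounds, call a mechanism \emph{$\eps$-private} if it is either $\eps$-GDP or $(\eps,\delta)$-DP. Note that $n\delta\le1/100$ by our standing assumption.

\begin{lemma}\label{lem:priv}
Let $P,Q$ be the output laws of an $\eps$-private mechanism on neighbors. Then $\mathrm{TV}(P,Q)\le0.6\eps$, and every bounded $\phi$ satisfies
\[
\E_P\phi-\E_Q\phi\le1.1\,\eps\sqrt{\E_Q\phi^2}+2\delta\|\phi\|_\infty .
\]
\end{lemma}

\begin{proof}
Under GDP, data processing gives $\mathrm{TV}\le\eps/\sqrt{2\pi}$ and $\chi^2(P\|Q)\le e^{\eps^2}-1$. The second claim follows by Cauchy--Schwarz.

Under DP, add $P(E)\le e^\eps Q(E)+\delta$ to $Q(E^c)\le e^\eps P(E^c)+\delta$. This gives $\mathrm{TV}\le(e^\eps-1+2\delta)/(e^\eps+1)\le\eps/2+\delta$. Integrating the DP inequality over the level sets of $\phi_+$ and $\phi_-$ gives $\E_P\phi-\E_Q\phi\le(e^\eps-1)\E_Q|\phi|+2\delta\|\phi\|_\infty$.
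\end{proof}

\subsection{Convex Geometry}

For an origin-symmetric body $B$, let $\|\cdot\|_B$ be the norm with unit ball $B$.

\begin{definition}[$K$-convexity constant]\label{def:K}
Let $B=\cK-\cK$. Then $\kappa$ is the least number such that every square-integrable $\phi:\R^d\to\R^d$, with $H=\E[\phi(Z)Z^\top]$, satisfies $\E\|HZ\|_B^2\le\kappa^2\,\E\|\phi(Z)\|_B^2$.
\end{definition}

Pisier proved that $\kappa\lesssim\log(2d)$. This, and the bounds for special bodies quoted in the introduction, follow from \cite[Chapter 2]{Pis89}. We also need the following classical results.

\begin{proposition}\label{prop:tools}\leavevmode
\begin{enumerate}
\item[(a)] (John; see \cite{Pis89}.) There are coordinates in which $\cG\subseteq B_2$ and some finitely supported distribution on unit vectors $g\in\cG$ has $\E gg^\top=I/d$.
\item[(b)] (Rogers--Shephard \cite{RS57}.) A convex body $\cY\subset\R^k$ has $\vol(\cY-\cY)\le4^k\vol(\cY)$.
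\item[(c)] (Harg\'e \cite{Har04}.) Suppose $\theta$ has an even log-concave density with respect to the law of a standard Gaussian $Z$. Then $\E\phi(\theta)\le\E\phi(Z)$ for every convex $\phi$.
\item[(d)] (Batson--Spielman--Srivastava \cite{BSS12}.) Let $A=\sum_jp_jg_jg_j^\top$ be a finite sum with $p_j\ge0$ and $g_j\in\R^d$. There are $q_j\ge0$, at most $4d$ of them nonzero, with $A/9\preceq\sum_jq_jg_jg_j^\top\preceq A$.
\end{enumerate}
\end{proposition}

\section{The Gaussian Width Mechanism}

In this section the losses are $1$-Lipschitz in the Euclidean norm, and $\cK$ is any nonempty compact convex set.

\begin{algorithm}[ht]
\caption{Gaussian Width Mechanism}\label{alg}
Set $T=\lceil3n^2\mu^2\rceil$, $m=\lceil36n^2\mu^2\rceil$, $\sigma=2\sqrt T/(n\mu)$ and $y_0=0$\;
\For{$t=1,\dots,T$}{
Draw independent standard Gaussian vectors $Z_t,Z_{t,1},\dots,Z_{t,m}$\;
$x_t\leftarrow\frac1m\sum_{l=1}^m\argmax_{x\in\cK}\ip{y_{t-1}+\sigma\sqrt{T-t+1}\,Z_{t,l}}{x}$\;
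$v_t\leftarrow\frac1n\sum_{i=1}^n\nabla f_i(x_t)$\;
$y_t\leftarrow y_{t-1}-v_t+\sigma Z_t$\;
}
\Return $\frac1T\sum_{t=1}^Tx_t$
\end{algorithm}

\begin{theorem}\label{thm:width}
Algorithm~\ref{alg} is $\mu$-GDP and has excess empirical risk at most $3w(\cK)/(n\mu)$.
\end{theorem}

\begin{proof}
The point $x_t$ is a post-processing of $y_{t-1}$. Given $x_t$, the vector $v_t$ has Euclidean sensitivity $2/n$. Each round is thus GDP with parameter $2/(n\sigma)=\mu/\sqrt T$, and composition gives privacy.

For utility, let $D_2$ be the Euclidean diameter of $\cK$, let $x^*$ minimize $F_\cD$ on $\cK$, and define
\[
\Phi_j(y)=\E h(y+\sigma\sqrt j\,Z),\qquad 0\le j\le T.
\]
For $j\ge1$ we have $\nabla\Phi_j(y)=\E\nabla h(y+\sigma\sqrt jZ)$. Differentiating the Gaussian density shows that, for every unit vector $u$,
\begin{equation}\label{eq:hess}
u^\top\nabla^2\Phi_j(y)u=\frac{1}{\sigma\sqrt j}\,\E\big[\ip u{\nabla h(y+\sigma\sqrt jZ)-x^*}\ip uZ\big]\le\frac{D_2}{\sigma\sqrt j}.
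\end{equation}

Fix a round $t$. Put $j=T-t+1$ and $\bar x_t=\nabla\Phi_j(y_{t-1})$. Given the past, $x_t$ is an average of $m$ independent points of $\cK$ with mean $\bar x_t$. Hence $\E\|x_t-\bar x_t\|_2\le D_2/\sqrt m$. The vector $Z_t$ is independent of $(y_{t-1},v_t)$, and $\|v_t\|_2\le1$. So \eqref{eq:hess} gives
\[
\E_{Z_t}\Phi_{j-1}(y_t)=\Phi_j(y_{t-1}-v_t)\le\Phi_j(y_{t-1})-\ip{v_t}{\bar x_t}+\frac{D_2}{2\sigma\sqrt j}.
\]
Sum over $t$, using $\Phi_0=h$ and $\Phi_T(0)=\sigma\sqrt T\,w(\cK)$:
\[
\E h(y_T)\le\sigma\sqrt T\,w(\cK)-\sum_t\E\ip{v_t}{\bar x_t}+\frac{D_2\sqrt T}{\sigma}.
\]
On the other hand, $\E h(y_T)\ge\E\ip{y_T}{x^*}=-\sum_t\E\ip{v_t}{x^*}$. By convexity of $F_\cD$, the excess risk is at most
\[
\frac1T\sum_t\E\ip{v_t}{x_t-x^*}\le\frac{\sigma w(\cK)}{\sqrt T}+\frac{D_2}{\sigma\sqrt T}+\frac{D_2}{\sqrt m}\le\frac{2w(\cK)+D_2/3}{n\mu}.
\]
The two endpoints of a diameter show that $w(\cK)\ge D_2/\sqrt{2\pi}\ge D_2/3$.
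\end{proof}

\section{DP Convex Optimization}

We now return to an arbitrary geometry.

\subsection{DP-ERM}

The minimum in \eqref{eq:gamma} is attained. Indeed, the feasible set is closed, and $\E h(SZ)\ge\rho\,\E\|SZ\|_2$ if $\cK$ contains a ball of radius $\rho$. Every feasible $S$ is invertible.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main-erm}]
Let $S$ attain \eqref{eq:gamma}, and use the variable $S^\top x$. Subgradients now lie in $S^{-1}\cG\subseteq B_2$, and the domain has width $w(S^\top\cK)=\E h(SZ)=\Gamma$. Apply Theorem~\ref{thm:width} and \eqref{eq:convert}.
\end{proof}

\begin{remark}\label{rem:theta}
Let $r:\cK\to[0,\Theta]$ be $1$-strongly convex in $\|\cdot\|$. Then $\Gamma\le\sqrt{2d\Theta}$. To see this, take the coordinates of Proposition~\ref{prop:tools}(a), with probabilities $p_j$ on vectors $g_j$. Then $Z$ has the law of $\sum_j\sqrt{dp_j}\,\gamma_jg_j$ for independent standard normals $\gamma_j$. The function $\phi(y)=\sup_{x\in\cK}\{\ip yx-\lambda r(x)\}$ is $(1/\lambda)$-smooth in the dual norm, and $\phi(0)\le0$. Adding the terms one at a time gives $\E\phi(Z)\le d/(2\lambda)$. Hence $\Gamma\le\E h(Z)\le\lambda\Theta+d/(2\lambda)$ for every $\lambda>0$.
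\end{remark}

\subsection{DP-SCO and Generalization Error}

\begin{theorem}\label{thm:transfer}
Let $\cM$ be any $(\eps,\delta)$-DP mechanism with outputs in $\cK$. Let $\alpha$ be its excess empirical risk, averaged over $\cD\sim\cP^n$. Then
\[
\E F_\cP(\cM(\cD))-\min_\cK F_\cP\le e^\eps(\alpha+2\Rad_n)+3\delta D.
\]
\end{theorem}

\begin{proof}
Let $x^*$ minimize $F_\cP$ on $\cK$. There is $\bar g\in\partial F_\cP(x^*)$ with $\ip{\bar g}{x-x^*}\ge0$ for all $x\in\cK$. Subdifferentiation commutes with expectation for Lipschitz convex functions \cite{RW82}. So there is a measurable choice $g_f\in\partial f(x^*)$ with $\E g_f=\bar g$. For $x\in\cK$ define
\[
\phi_f(x)=\big[f(x)-f(x^*)-\ip{g_f}{x-x^*}\big]+\ip{\bar g}{x-x^*}.
\]
Both summands are nonnegative, and $\phi_f\le3D$. Also $\E_f\phi_f(x)=F_\cP(x)-F_\cP(x^*)$.

Let $\cD^{(i)}$ be $\cD$ with $f_i$ replaced by an independent copy. Condition on both datasets and integrate the DP inequality over the level sets of $\phi_{f_i}$. This gives
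\[
\E\phi_{f_i}(\cM(\cD^{(i)}))\le e^\eps\,\E\phi_{f_i}(\cM(\cD))+3\delta D.
\]
The left side is the excess population loss, since $f_i$ is independent of $\cD^{(i)}$. Now average over $i$. With $\hat g=\frac1n\sum_ig_{f_i}$,
\[
\frac1n\sum_i\E\phi_{f_i}(\cM(\cD))=\E\big[F_\cD(\cM(\cD))-F_\cD(x^*)\big]+\E\ip{\bar g-\hat g}{\cM(\cD)-x^*}\le\alpha+\E h(\bar g-\hat g).
\]
Symmetrization and the sublinearity of $h$ give $\E h(\bar g-\hat g)\le2\Rad_n$.
\end{proof}

In particular, the mechanism of \cite{GLL22}, tuned only for empirical risk, already has optimal population loss. The next lemma collects what we need about $\Rad_n$. Parts (a) and (b) are standard (cf.\ \cite{Sri12}).

\begin{lemma}\label{lem:rad}\leavevmode
\begin{enumerate}
\item[(a)] $\Rad_n\ge D/\sqrt{8n}$.
\item[(b)] Every algorithm, private or not, has excess population loss at least $\Rad_n/6$ for some $\cP$.
\item[(c)] If $n\ge d$, then $\Gamma\le6\sqrt{dn}\,\Rad_n$.
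\end{enumerate}
\end{lemma}

\begin{proof}
Write $R_n=n\Rad_n$. This sequence is nondecreasing and subadditive. We use Khintchine's inequality $\E|\xi_1+\dots+\xi_m|\ge\sqrt{m/2}$.

(a) Take all $g_i$ equal to a vector $g\in\cG$ with $h(g)+h(-g)=D$.

(b) Repeat three times each of the $n$ vectors attaining $R_n$, to get $g_1,\dots,g_{3n}$. Since $\E|\xi_1+\xi_2+\xi_3|=3/2$, Jensen's inequality gives $\E h(\sum_{i\le3n}\xi_ig_i)\ge\frac32R_n$. Draw the signs at random, and let $\cP$ be uniform on the $3n$ losses $-\xi_i\ip{g_i}\cdot$. Given the sampled indices, the output $x$ is independent of all other signs. Hence $\E\ip{\sum_i\xi_ig_i}x\le R_n$. The average excess loss is at least $(\frac32R_n-R_n)/(3n)$.

(c) Take the coordinates and distribution of Proposition~\ref{prop:tools}(a), so that $\Gamma\le w(\cK)$. Draw $g_1,\dots,g_n$ independently, and let $W=\frac d{2n}\sum_ig_ig_i^\top$. Then $\E W=I/2$ and $\E W^2\preceq\frac14(d/n+1)I\preceq I/2$. Since $\sqrt t\ge(3t-t^2)/2$ for $t\ge0$, we get $\E W^{1/2}\succeq I/2$. Increasing a Gaussian covariance increases the mean of a convex function. Together with Jensen's inequality, this gives
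\[
\tfrac12w(\cK)\le\E h\big((\E W^{1/2})Z\big)\le\E h(W^{1/2}Z)=\sqrt{\tfrac d{2n}}\;\E h\Big(\sum_i\gamma_ig_i\Big),
\]
where the $\gamma_i$ are independent standard normals.

Condition on the $g_i$ and the $|\gamma_i|$, and let $m_i=\lceil\gamma_i^2\rceil$. A sum of $m_i$ signs has mean absolute value at least $|\gamma_i|/\sqrt2$. The function $t\mapsto\E h(\sum_it_i\xi_ig_i)$ is convex, and nondecreasing in each $|t_i|$. So the conditional mean of $h(\sum_i\gamma_ig_i)$ is at most
\[
\sqrt2\,R_{m_1+\dots+m_n}\le\sqrt2\Big(1+\frac1n\sum_im_i\Big)R_n.
\]
As $\E m_i\le2$, we conclude that $w(\cK)\le6\sqrt{d/n}\,R_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-sco}]
Lemma~\ref{lem:rad}(a) gives $3\delta D\le0.1\Rad_n$. So Theorem~\ref{thm:transfer} proves the first claim, and the DP-ERM upper bound then gives the DP-SCO upper bound. The lower bound combines Lemma~\ref{lem:rad}(b) with Corollary~\ref{cor:lower} below. If $n\ge d\log(1/\delta)/\eps^2$, Lemma~\ref{lem:rad}(c) makes the upper bound $O(\Rad_n)$. This matches the non-private lower bound in Lemma~\ref{lem:rad}(b).
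\end{proof}

\section{Information-theoretic Lower Bound in Every Geometry}

Call a mechanism \emph{stable} if its output laws on neighbors are within total variation distance $0.6\eps$. This is the only property used in this section. Let $b=\lfloor1/\eps\rfloor$. Suppose two datasets differ in at most $b$ entries, and $E_0,E_1$ are disjoint events. By the triangle inequality, the two output laws satisfy
\begin{equation}\label{eq:twopoint}
P_0(E_0^c)+P_1(E_1^c)\ge0.4.
\end{equation}

\subsection{The Optimal Ellipsoid}

The risks, $\Gamma$ and $\kappa$ do not change under linear changes of variable. For the rest of this section we therefore assume that $S=I$ attains \eqref{eq:gamma}.

\begin{lemma}\label{lem:dual}
There is a finitely supported distribution $\pi$ on $\{g\in\cG:\|g\|_2=1\}$ such that $A=\E_\pi gg^\top$ satisfies
\[
\E\|AZ\|_{\cK-\cK}\le\kappa/\Gamma.
\]
\end{lemma}

\begin{proof}
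Let $H=\E[\nabla h(Z)Z^\top]$. This is the Hessian at $0$ of $y\mapsto\E h(y+Z)$, so it is symmetric. Its trace is $\E\ip{\nabla h(Z)}Z=\Gamma$. The set $C=\{g\in\cG:\|g\|_2=1\}$ is compact. It is nonempty, since otherwise $S$ could be shrunk.

We claim that $H/\Gamma\in\conv\{gg^\top:g\in C\}$. If not, a symmetric matrix $E$ strictly separates the two. All the matrices being separated have trace one. After subtracting a multiple of $I$ from $E$, we thus have
\[
\tr(EH)<0<\min_{g\in C}g^\top Eg.
\]
Let $S_t=I+tE$. Uniformly over $g\in\cG$,
\[
\|S_t^{-1}g\|_2^2=\|g\|_2^2-2t\,g^\top Eg+O(t^2).
\]
On a neighborhood of $C$, the form $g^\top Eg$ is bounded below by a positive number. On the rest of $\cG$, the length $\|g\|_2$ is bounded away from $1$. So $S_t$ is feasible for small $t>0$. But dominated convergence gives $\E h(S_tZ)=\Gamma+t\tr(EH)+o(t)<\Gamma$, a contradiction.

Hence $A=H/\Gamma$ has the required form. Finally, fix $x_0\in\cK$ and apply Definition~\ref{def:K} to $\phi=\nabla h-x_0$, which takes values in $\cK-\cK$. This gives $\E\|HZ\|_{\cK-\cK}\le\kappa$.
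\end{proof}

\subsection{Centrally Symmetric Domains}

\begin{theorem}\label{thm:lower-sym}
If $\cK$ is centrally symmetric and $n\ge8d/\eps$, every stable mechanism has excess empirical risk $\gtrsim\Gamma/(\kappa n\eps)$ on some dataset.
\end{theorem}

\begin{proof}
Translate so that $\cK=-\cK$. The matrix $A$ of Lemma~\ref{lem:dual} then has $\E\|AZ\|_\cK\le2\kappa/\Gamma$. By Proposition~\ref{prop:tools}(d), there are $M\le4d$ unit vectors $g_j\in\cG$ and weights $q_j\ge0$ with
\begin{equation}\label{eq:sparse}
\sum_{j=1}^Mq_jg_jg_j^\top\preceq A,\qquad\sum_{j=1}^Mq_j\ge\frac19.
\end{equation}
Let $V$ be the matrix with columns $g_j$, and let $\cZ=V[-1,1]^M\subseteq M\cG$. Put $c_0=0.15e^{-8}$ and $\tau=c_0\Gamma/(4\kappa)$.

\paragraph{The datasets.}
Define
\[
\psi(x)=\max_{v\in\cZ}\Big\{\ip vx-\frac\tau2v^\top Av\Big\},
\]
and let $\hat\theta(x)$ be the maximizer of least Euclidean norm. The function $\psi/M$ is a valid loss. For $u\in[-1,1]^M$, the dataset $\cD_u$ has, in fixed positions:
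\begin{itemize}
\item $b$ copies of $-u_j\ip{g_j}\cdot$ for each $j$;
\item $bM$ copies of $\psi/M$;
\item the zero loss everywhere else.
\end{itemize}
This is possible because $2bM\le8d/\eps\le n$. With $\theta=Vu$, the empirical loss is $\frac bn(\psi(x)-\ip\theta x)$.

The objective defining $\psi$ is a concave quadratic in $v$, and $\theta\in\cZ$. First-order optimality of $\hat\theta=\hat\theta(x)$ therefore gives
\[
\psi(x)-\ip\theta x\ge-\frac\tau2\theta^\top A\theta+\frac\tau2(\hat\theta-\theta)^\top A(\hat\theta-\theta).
\]
At $x=\tau A\theta$, the left side equals $-\frac\tau2\theta^\top A\theta$. So whenever $\tau A\theta\in\cK$, \eqref{eq:sparse} shows that the excess risk of $x$ is at least
\begin{equation}\label{eq:excess}
\frac{b\tau}{2n}\sum_jq_j\ip{g_j}{\hat\theta(x)-\theta}^2.
\end{equation}

\paragraph{The prior.}
Draw $u$ from $[-1,1]^M$ with density proportional to $\exp(-\|Vu\|_2^2/2)$. The image under $V$ of the uniform measure on the cube has an even log-concave density on the range of $V$. Hence $\theta$ has an even log-concave density with respect to the standard Gaussian on that subspace. Proposition~\ref{prop:tools}(c) and Jensen's inequality give $\E\phi(\theta)\le\E\phi(Z)$ for all convex $\phi$ on $\R^d$. In particular, using Markov's inequality for the second bound,
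\begin{equation}\label{eq:prior}
\E\ip{g_j}\theta^2\le1,\qquad\Pr[\tau A\theta\notin\cK]\le\frac{2\tau\kappa}\Gamma=\frac{c_0}2.
\end{equation}

\paragraph{Each direction stays uncertain.}
Fix $j$ and write $\ip{g_j}\theta=u_j+a_j$, where $a_j$ depends only on the other coordinates $u_{-j}$. By \eqref{eq:prior},
\[
\Pr[|a_j|\le3]\ge\Pr[|\ip{g_j}\theta|\le2]\ge\tfrac34.
\]
Given $u_{-j}$, the density of $u_j$ on $[-1,1]$ is proportional to $e^{-(u_j+a_j)^2/2}$. When $|a_j|\le3$, it is at least $e^{-8}/2$ everywhere.

Let $\hat\theta$ be $\hat\theta(\cdot)$ evaluated at the mechanism's output. Pair each value $u_j=t\in[-1,0]$ with $u_j=t+1$. The two datasets differ in $b$ entries, and their values of $\ip{g_j}\theta$ differ by one. Integrating \eqref{eq:twopoint} over $t$ gives
\[
\Pr\Big[|\ip{g_j}{\hat\theta-\theta}|\ge\tfrac12\Big]\ge\frac34\cdot\frac{e^{-8}}2\cdot0.4=c_0.
\]
By \eqref{eq:prior}, this event and $\tau A\theta\in\cK$ occur together with probability at least $c_0/2$. By \eqref{eq:sparse} and \eqref{eq:excess}, the average excess risk is at least
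\[
\frac{b\tau}{2n}\cdot\frac19\cdot\frac14\cdot\frac{c_0}2\gtrsim\frac{\Gamma}{\kappa n\eps}.\qedhere
\]
\end{proof}

\subsection{General Domains}

\begin{theorem}\label{thm:lower-gen}
For any convex body $\cK$ and $n\ge d/\eps$, every stable mechanism has excess empirical risk $\gtrsim\Gamma/(\kappa\log^{3/2}(2d)\,n\eps)$ on some dataset. All losses in this dataset have the form $|\ip gx-y|$.
\end{theorem}

\begin{proof}
We first find a linear image of $\cK$ with large volume. Take $\pi$ and $A$ from Lemma~\ref{lem:dual}. The eigenvalues $\lambda_1\ge\dots\ge\lambda_d$ of $A$ sum to one, so $k\lambda_k\ge1/(1+\log d)$ for some $k$. Let $U$ have independent rows $g_1,\dots,g_k\sim\pi$. The vectors $Ag_i$ have second moment $A^3$, so the Cauchy--Binet formula gives
\[
\E\det(UA^2U^\top)=k!\sum_{|I|=k}\prod_{i\in I}\lambda_i^3\ge k!\,\lambda_k^{3k}.
\]
Fix a $U$ whose determinant is at least this large, and let $\cY=U\cK\subset\R^k$.

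With $\tau=\Gamma/(2\kappa)$, the Gaussian vector $\tau UAZ$ lies in $\cY-\cY$ with probability at least $1/2$. Its density is at most $(2\pi\tau^2)^{-k/2}(k!\,\lambda_k^{3k})^{-1/2}$. Hence $\vol(\cY-\cY)>\tau^k(k!\,\lambda_k^{3k})^{1/2}$. By Proposition~\ref{prop:tools}(b) and $k!\ge(k/e)^k$,
\[
k!\vol(\cY)>\Lambda^k,\qquad\text{where }\Lambda=\frac{\tau}{4\,(e(1+\log d))^{3/2}}.
\]

Next we find a projection with long chords in every coordinate direction. For $I\subseteq[k]$, let $\cY_I$ be the projection of $\cY$ onto the coordinates in $I$, with $\vol(\cY_\emptyset)=1$. Choose $I$ to maximize $|I|!\vol(\cY_I)/\Lambda^{|I|}$. Then $m=|I|\ge1$, and maximality gives
\[
\vol(\cY_I)\ge\frac\Lambda m\vol(\cY_{I\setminus\{i\}})\qquad\text{for all }i\in I.
\]
Draw $y$ uniformly from $\cY_I$, and let $\ell_i$ be the length of the chord of $\cY_I$ through $y$ in direction $i$. The chords shorter than $\Lambda/(2m)$ fill volume at most $\frac\Lambda{2m}\vol(\cY_{I\setminus\{i\}})$. So $\ell_i\ge\Lambda/(2m)$ with probability at least $1/2$.

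For each $i\in I$, give $b$ users the loss $|\ip{g_i}x-y_i|$. Give all other users the zero loss. The minimum over $\cK$ is zero, because $y\in\cY_I$. Given the other coordinates, $y_i$ is uniform on its chord. Pair the points of the chord at distance $\ell_i/2$ and apply \eqref{eq:twopoint}. The output $x$ then has $|\ip{g_i}x-y_i|\ge\ell_i/4$ with conditional probability at least $0.2$. Thus $\E|\ip{g_i}x-y_i|\ge\Lambda/(80m)$. Summing over $I$, the average excess risk is at least $b\Lambda/(80n)$.
\end{proof}

The following corollary completes the proofs of Theorems~\ref{thm:main-erm} and~\ref{thm:main-sco}.

\begin{corollary}\label{cor:lower}
Let $n\ge8d/\eps$. For every $\eps$-private mechanism, both the worst-case excess empirical risk and the worst-case excess population loss are $\gtrsim\Gamma/(L_\cK n\eps)$.
\end{corollary}

\begin{proof}
The mechanism $\cM$ is stable by Lemma~\ref{lem:priv}, so the two theorems give the empirical claim. Now let $\cM'(\cD)$ run $\cM$ on $n$ entries drawn from $\cD$ with replacement. The excess empirical risk of $\cM'$ on $\cD$ equals the excess population loss of $\cM$ on the uniform distribution over $\cD$. Changing one entry of $\cD$ changes one resampled entry in expectation. Hence $\cM'$ is stable too, and the same theorems apply to it.
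\end{proof}

\section{Rates for All Sample Sizes}

This section proves Theorem~\ref{thm:main-high}. We state the upper bounds under GDP. They carry over to $(\eps,\delta)$-DP by \eqref{eq:convert}, and then to DP-SCO by Theorem~\ref{thm:transfer}.

\begin{lemma}[Lifting]\label{lem:lift}
Let $\cL$ be a compact convex set in a Euclidean space, and let $\Pi$ be a linear map with $\Pi\cL=\cK$. Suppose $\|\Pi(z-z')\|\le\alpha+\beta\|z-z'\|_2$ for all $z,z'\in\cL$, where $\beta>0$. Then $\ERM(\mu)\le\alpha+3\beta w(\cL)/(n\mu)$.
\end{lemma}

\begin{proof}
Replace each loss $f$ by $\tilde f(z)=\min_{z'\in\cL}\{f(\Pi z')+\beta\|z-z'\|_2\}$. This function is convex and $\beta$-Lipschitz in the Euclidean norm. On $\cL$ it satisfies $f(\Pi z)-\alpha\le\tilde f(z)\le f(\Pi z)$. Run Algorithm~\ref{alg} on $\cL$ with the losses $\tilde f/\beta$, and apply $\Pi$ to the output.
\end{proof}

\subsection{Geometries Invariant under Signed Permutations}

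Suppose $\cK$ and $\cG$ are invariant under permutations and sign changes of coordinates. By convexity, they are also closed under decreasing the absolute values of coordinates. Let $\mathbf 1_m$ be the indicator vector of the first $m$ coordinates. Define
\[
a_m=\max\{a:a\mathbf 1_m\in\cK\},\qquad b_k=\max\{b:b\mathbf 1_k\in\cG\},
\]
\[
\Psi(N)=\max_{1\le k\le m\le d}a_mb_k\min\Big\{k,\frac{m\sqrt k}N\Big\}.
\]

\begin{theorem}\label{thm:symmetric}
For all $n$, we have $\ERM(\mu)\lesssim\log^3(2d)\,\Psi(n\mu)$. Conversely, for every $\eps$-private mechanism, both the worst-case excess empirical risk and the worst-case excess population loss are at least $\Psi(n\eps)/160$.
\end{theorem}

\begin{proof}[Proof of the upper bound]
Put $N=n\mu$ and $\Psi=\Psi(N)$. For $k>m$, averaging over permutations gives $ma_m\le ka_k$. Therefore
\begin{equation}\label{eq:allpairs}
a_mb_k\min\{k,\,m,\,m\sqrt k/N\}\le\Psi\qquad\text{for all }k,m\le d.
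\end{equation}
From here on, $k$ and $m$ range over the $J=\lfloor\log_2d\rfloor+1$ powers of two that are at most $d$.

Sort the coordinates of $x\in\cK$ by decreasing absolute value, and let $x^m$ keep those of rank in $[m,2m)$. Then $x=\sum_mx^m$, and $x^m$ has at most $m$ nonzero entries, each of size at most $a_m$. Likewise every $g\in\cG$ is a sum of vectors $g^k$ with at most $k$ nonzero entries, each of size at most $b_k$.

For a tuple $z=(z^m)_m$ of vectors in $\R^d$, let $\Pi z=\sum_mma_mz^m$, and define
\[
\cL=\{z:\ \Pi z\in\cK,\ \ \|z^m\|_1\le1\text{ and }\|z^m\|_\infty\le1/m\text{ for all }m\}.
\]
The decomposition above shows that $\Pi\cL=\cK$. Also $w(\cL)\le J\sqrt{2\log(2d)}\le2J^{3/2}$. For $u\in\cL-\cL$ and $g\in\cG$, \eqref{eq:allpairs} gives
\[
ma_m\ip{g^k}{u^m}\le a_mb_k\min\{2k,\,2m,\,m\sqrt k\,\|u^m\|_2\}\le\Psi\,(2+N\|u^m\|_2).
\]
Summing over $k$ and $m$ yields $\|\Pi u\|\le2J^2\Psi+J^{3/2}N\Psi\|u\|_2$. Lemma~\ref{lem:lift} now gives $\ERM(\mu)\le8J^3\Psi$.
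\end{proof}

\begin{proof}[Proof of the lower bound]
Fix $k\le m$, and choose $r=\lfloor m/k\rfloor$ disjoint blocks of size $k$ in $[m]$. For a block $B$ and signs $s\in\{\pm1\}^B$, consider the valid loss
\[
f_{B,s}(x)=b_k\sum_{j\in B}|x_j-a_ms_j|.
\]
Let $z_j$ be $x_j/a_m$ clipped to $[-1,1]$. Then $f_{B,s}(x)\ge a_mb_k(k-\ip{z_B}s)$. Equality holds on the cube $a_m[-1,1]^m\times\{0\}$, which lies in $\cK$.

Draw $p$ uniformly from $[-1,1]^m$. A user assigned to block $B$ holds $f_{B,s}$, where $s$ has independent coordinates with mean $p_B$. Unassigned users hold the zero loss. Fix an assignment, and let $s_1,\dots,s_\ell$ be the sign vectors in block $B$. Let $z$ be computed from the mechanism's output. For $j\in B$, differentiating the product measure gives
\[
(1-p_j^2)\,\frac{\partial}{\partial p_j}\E[z_j\mid p]=\E\Big[z_j\sum_{i=1}^\ell(s_{ij}-p_j)\ \Big|\ p\Big].
\]
Integrating by parts in $p_j$ and summing over $j$ gives the fingerprinting identity
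\begin{equation}\label{eq:finger}
2\,\E\ip{z_B}{p_B}=\sum_{i=1}^\ell\E\ip{z_B}{s_i-p_B}.
\end{equation}
Suppose user $i$'s loss is replaced by zero. Then $\ip{z_B}{s_i-p_B}$ has mean zero and second moment at most $k$. It is always bounded by $2k$. Apply Lemma~\ref{lem:priv} conditionally on $p$ and the data, and then Jensen's inequality. This shows that each term on the right of \eqref{eq:finger} is at most $\eta=1.1\eps\sqrt k+4\delta k$.

Let $\ell_0=\min\{n,\lfloor\sqrt k/(10\eps)\rfloor\}\ge1$, so that $\ell_0\eta\le0.15k$. Let $n'=\min\{n,r\ell_0\}$.

For the empirical risk, assign $n'$ users, at most $\ell_0$ to each block. In a block with $\ell\ge1$ users, \eqref{eq:finger} gives
\[
\E\sum_i\ip{z_B}{s_i}=(\ell+2)\,\E\ip{z_B}{p_B}\le\tfrac32\ell^2\eta\le\tfrac14\ell k.
\]
The best point of the cube achieves $\E\|\sum_is_i\|_1\ge\ell\,\E\|p_B\|_1=\ell k/2$, in all blocks at once. So the average excess risk is at least $a_mb_kk\,n'/(4n)$.

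For the population loss, assign each user independently: to a uniformly random block with probability $n'/n$, and to no block otherwise. Given $p$, this defines a distribution $\cP$. Each block receives at most $\ell_0$ users in expectation. Thus \eqref{eq:finger} gives $\E\ip{z_B}{p_B}\le\ell_0\eta/2\le k/4$, while the best point of the cube achieves $k/2$ on average. The average excess loss is again at least $a_mb_kk\,n'/(4n)$.

Finally, $n'/n\ge\min\{1,m/(40\sqrt k\,n\eps)\}$. Maximizing over $k\le m$ completes the proof.
\end{proof}

\subsection{\texorpdfstring{$\ell_p$}{lp} Geometry for \texorpdfstring{$p>2$}{p>2}}

A more careful lift removes the logarithms in this case.

\begin{theorem}\label{thm:lp}
Let $2<p\le\infty$, let $\cK=B_p$, and let the norm be $\ell_p$. Define
\[
\rho_p(N)=\min\{1,(\sqrt d/N)^{2/p},d^{1-1/p}/N\}.
\]
Then $\ERM(\mu)=\Theta_p(\rho_p(n\mu))$. Moreover, $\ERM(\eps,\delta)$ and $\SCO(\eps,\delta)$ are both $\gtrsim\rho_p(n\eps)$.
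\end{theorem}

\begin{proof}
Here $a_m=m^{-1/p}$ and $b_k=k^{1/p-1}$. Taking $m=d$ gives
\[
\Psi(N)\ge(k/d)^{1/p}\min\{1,d/(\sqrt kN)\}.
\]
Choose $k=d$ if $N\le\sqrt d$, $k=1$ if $N\ge d$, and $k=\lfloor d^2/N^2\rfloor$ otherwise. This shows that $\Psi(N)\ge\rho_p(N)/2$, and Theorem~\ref{thm:symmetric} gives all the lower bounds.

For the upper bound, let $N=n\mu$. The risk is always at most $2$. Since $\cG\subseteq B_2$ and $w(B_p)\le d^{1-1/p}$, Theorem~\ref{thm:width} gives $3d^{1-1/p}/N$. It remains to obtain the middle term for $p<\infty$.

Let $t_j=2^jd^{-1/p}$ for $0\le j\le J$, where $t_J\ge1$. Consider arrays $z=(z_{ji})$ with the Euclidean norm $|z|^2=\sum_{j,i}t_j^pz_{ji}^2$. Define $(\Pi z)_i=\sum_jt_jz_{ji}$ and
\[
\cL=\Big\{z:\ \Pi z\in B_p,\ \ |z_{ji}|\le1,\ \ \sum_{j,i}t_j^p|z_{ji}|\le1+2^p\Big\}.
\]
Given $x\in B_p$, place each coordinate $x_i$ at the least level $j$ with $|x_i|\le t_j$. That level has $t_j^p\le1/d+2^p|x_i|^p$. Hence $\Pi\cL=B_p$.

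For $u\in\cL-\cL$, define $s_i\ge0$ by $s_i^p=\sum_jt_j^pu_{ji}^2$. Then $|u_{ji}|\le\min\{2,(s_i/t_j)^{p/2}\}$. Summing separately over $t_j\le s_i$ and $t_j>s_i$ gives $|(\Pi u)_i|\le C_ps_i$, where $C_p=4+1/(1-2^{1-p/2})$. So for every $\alpha>0$,
\[
\|\Pi u\|_p\le C_p|u|^{2/p}\le C_p\big(\alpha+\alpha^{1-p/2}|u|\big).
\]

To bound the width, write $t_j^{p/2}=\beta_j/\sqrt d$ with $\beta_j=2^{jp/2}\ge2^j$. For $z\in\cL$ and independent standard normals $\gamma_{ji}$,
\[
\sum_{j,i}t_j^{p/2}\gamma_{ji}z_{ji}\le\sqrt d\sum_{j,i}t_j^p|z_{ji}|+\frac1{\sqrt d}\sum_{j,i}\beta_j(|\gamma_{ji}|-\beta_j)_+.
\]
Since $\beta\,\E(|\gamma|-\beta)_+\le\E|\gamma|^3/\beta\le2/\beta$, we get $w(\cL)\le(5+2^p)\sqrt d$. Apply Lemma~\ref{lem:lift}, choosing $\alpha=(\sqrt d/N)^{2/p}$ in the bound on $\|\Pi u\|_p$.
\end{proof}

\subsection{\texorpdfstring{$\ell_1$}{l1} Geometry}

Here we let the noise covariance depend on the current iterate, and use the square-root potential from the bandit literature \cite{AB09}.

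\begin{theorem}\label{thm:l1}
Let the norm be $\ell_1$. For every $\cK\subseteq B_1$, we have $\ERM(\mu)\le18\sqrt d/(n\mu)$. For $\cK=B_1$, we have $\ERM(\mu)\asymp\min\{1,\sqrt d/(n\mu)\}$.
\end{theorem}

\begin{proof}
The lower bound is Theorem~\ref{thm:symmetric} with $k=m=d$.

For the upper bound, first let $\cK=B_1$. Writing $x=z^+-z^-$ moves the problem to the simplex $\Delta\subset\R^m$, with $m=2d$ and subgradients in $[-1,1]^m$. Set $s=2/(n\mu)$ and
\[
\Phi(y)=\max_{z\in\Delta}\Big\{\ip yz+2s\sum_i\sqrt{z_i}\Big\}.
\]
The maximizer $z=\nabla\Phi(y)$ lies in the relative interior of $\Delta$. The function $-2s\sum_i\sqrt{z_i}$ has Hessian $\frac s2\diag(z_i^{-3/2})$, so $0\preceq\nabla^2\Phi(y)\preceq\frac2s\diag(z_i^{3/2})$. In particular each $z_i^{3/2}$ is Lipschitz in $y$. Taylor's formula then gives, with a constant $C_s$ depending only on $s$,
\begin{equation}\label{eq:taylor}
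\Phi(y+u)\le\Phi(y)+\ip zu+\frac1s\sum_iz_i^{3/2}u_i^2+C_s\|u\|_2^3.
\end{equation}

Start from $y_0=0$. In round $t\le T$, let $z_t=\nabla\Phi(y_{t-1})$ and $q_i=(z_{t,i}+1/m)/2$. Let $v_t$ be the average subgradient at $z_t$. Update $y_t=y_{t-1}-v_t/T+\zeta_t$, where the coordinates of $\zeta_t$ are independent with law $\cN(0,s^2/(Tq_i))$. Output the average of the $z_t$.

Measured in units of the noise, the squared sensitivity of a round is at most
\[
\sum_i\Big(\frac2{nT}\Big)^2\frac{Tq_i}{s^2}=\frac{\mu^2}T.
\]
So the algorithm is $\mu$-GDP. Since $q_i\ge\sqrt{z_{t,i}/m}$, we have $\sum_iz_{t,i}^{3/2}/q_i\le\sqrt m$. Since $q_i\ge1/(2m)$, the cubic terms in \eqref{eq:taylor} have total expectation $O_{s,m}(T^{-1/2})$. Now sum \eqref{eq:taylor} over the rounds. Use $\Phi(0)=2s\sqrt m$, and $\Phi(y_T)\ge\ip{y_T}{z^*}$ for an empirical minimizer $z^*$. This gives
\[
\frac1T\sum_t\E\ip{v_t}{z_t-z^*}\le3s\sqrt m+O_{s,m}(T^{-1/2}),
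\]
which is at most $9\sqrt d/(n\mu)$ for large $T$.

For $\cK\subseteq B_1$, run this algorithm on $B_1$ with the losses $\frac12(f+\mathrm{dist}_{\ell_1}(\cdot,\cK))$, and return an $\ell_1$-nearest point of $\cK$. The risk bound at most doubles.
\end{proof}

\begin{remark}
This example shows that $L_\cK$ cannot be replaced by an absolute constant in Theorem~\ref{thm:main-erm}. If $[-1,1]^d\subseteq SB_2$, averaging over the vertices gives $\tr((SS^\top)^{-1})\le1$. So at least half of the coordinates of $SZ$ have variance at least $d/2$ given all the others. Sudakov's inequality \cite{Ver18} then yields $\Gamma\gtrsim\sqrt{d\log d}$ for $\cK=B_1$.
\end{remark}

\subsection{Euclidean Losses on an Arbitrary Domain}

Let the norm be Euclidean, as in \cite{GLL22}. Let $M(r)$ be the largest number of points of $\cK$ with pairwise distances greater than $r$, and define
\[
\mathcal E=\sup_{r>0}\ r\min\Big\{1,\frac{\sqrt{\log M(r)}}{n\mu}\Big\}.
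\]
Packing and chaining have been used in a similar way for linear queries \cite{BBNS19}.

\begin{theorem}
For every convex body and every $n$, we have $\mathcal E\lesssim\ERM(\mu)\lesssim\mathcal E\log(2n)$.
\end{theorem}

\begin{proof}
For the lower bound, fix $r$ with $M=M(r)\ge2$. Let $b=\min\{n,\lfloor\mu^{-1}\sqrt{(\log M)/2}\rfloor\}\ge1$. The balls of radius $r/2$ around the $M$ points are disjoint. On the all-zero dataset, one of them has output probability at most $1/M$; call its center $s$. Now give $b$ users the loss $\|x-s\|_2$. By group privacy and Cauchy--Schwarz, that ball has probability at most $(e^{b^2\mu^2}/M)^{1/2}\le2^{-1/4}$. So the risk is $\gtrsim rb/n$.

For the upper bound, let $\mathcal X\subseteq\cK$ be a maximal set with pairwise distances greater than $2\mathcal E$. Restricting the domain to $\conv\mathcal X$ raises the minimum by at most $2\mathcal E$. For $r>\mathcal E$, the definition of $\mathcal E$ forces $\sqrt{\log M(r)}\le\mathcal En\mu/r$. It also gives $\mathcal E\ge D/n$. By Dudley's inequality \cite{Ver18},
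\[
w(\conv\mathcal X)=w(\mathcal X)\lesssim\int_0^D\sqrt{\log M(\max\{r,2\mathcal E\})}\,dr\lesssim\mathcal En\mu\log(2n).
\]
Apply Theorem~\ref{thm:width} on $\conv\mathcal X$.
\end{proof}

\section{Lower Bound for the Exponential Mechanism}

A \emph{regularized exponential mechanism} samples from the law proportional to $e^{-kF_\cD(x)}\,d\nu(x)$. The number $k>0$ and the probability measure $\nu$ on $\cK$ may depend on anything except the data. This covers every regularizer, convex or not.

Such a mechanism has a single temperature. Accuracy in $d$ directions forces $k$ to be large, and a large $k$ leaks too much along the longest direction of $\cK$.

\begin{theorem}\label{thm:exp}
Let $d\ge2$ and let the norm be Euclidean. Suppose $\cK$ has diameter $D$ and contains a ball of radius $\rho$, and let $n\eps\ge D\sqrt d/\rho$. Then every $\eps$-private regularized exponential mechanism has excess empirical risk greater than $\alpha=D\sqrt d/(200\,n\eps)$ on some dataset.
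\end{theorem}

\begin{proof}
Suppose the risk is at most $\alpha$ on every dataset. Note that $\alpha\le\rho/200$.

We first bound $k$ from below. Take a ball of radius $8\alpha$ inside $\cK$, with center $s_0$. By comparing volumes, it contains $2^d$ points with pairwise distances greater than $4\alpha$. Let $P_s$ be the output law when all users hold $\|x-s\|_2$. For each of these points $s$, Markov's inequality shows that $P_s$ puts mass at least $1/2$ within distance $2\alpha$ of $s$. The objectives for $s$ and $s_0$ differ by at most $8\alpha$ everywhere, so $P_{s_0}\ge e^{-16k\alpha}P_s$. Summing over the disjoint balls gives $2^{d-1}e^{-16k\alpha}\le1$. Hence
\begin{equation}\label{eq:cold}
k\ge\frac{d}{50\alpha}.
\end{equation}

Let $u$ be a unit vector along a diameter of $\cK$. Then $X=\ip ux$ ranges over an interval of length $D$. For each integer $j$ with $|j|\le n$, give the first $|j|$ users the loss $-\mathrm{sign}(j)X$ and the rest the zero loss. Let $m_j$ be the mean of $X$ under the output law. Put $b=\lceil4n\alpha/D\rceil\le n$. Accuracy places $m_b$ and $m_{-b}$ within $n\alpha/b\le D/4$ of opposite ends of the interval. Thus $m_b-m_{-b}\ge D/2$.

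Let $P,Q$ be the output laws for $j$ and $j+1$, whose datasets are neighbors. Then $dQ/dP=e^L$, where $L=(k/n)(X-x_0)$ for some $x_0$ in the range of $X$. Therefore
\[
m_{j+1}-m_j=\E_P\big[(X-x_0)(e^L-1)\big].
\]
Under $\eps$-GDP, this equals $n/k$ times the sum of the two KL divergences between $P$ and $Q$. It is thus at most $n\eps^2/k$.

Under $(\eps,\delta)$-DP, the region $|L|\le2\eps$ contributes at most $5n\eps^2/k$. Where $L>2\eps$, we have $e^L-1\le2(e^L-e^\eps)$, so this region contributes at most $2\delta D$. Exchanging $P$ and $Q$ gives the same bound for $L<-2\eps$. In both privacy models, then,
\[
m_{j+1}-m_j\le\frac{5n\eps^2}k+4\delta D.
\]

Sum over the $2b$ steps from $-b$ to $b$. Use $8b\delta\le0.08$, the bound \eqref{eq:cold}, and $b\le\sqrt d/(50\eps)+1$. We obtain
\[
0.42\le\frac{10\,bn\eps^2}{kD}\le\frac{500\,bn\eps^2\alpha}{dD}=\frac{2.5\,b\eps}{\sqrt d}\le0.05+0.25,
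\]
a contradiction.
\end{proof}

For $\cK=B_1$ we have $D=2$, $\rho=d^{-1/2}$ and $w(\cK)\le\sqrt{2\log(2d)}$. So Theorems~\ref{thm:width} and~\ref{thm:exp} together give Theorem~\ref{thm:main-exp}.

\end{document}
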